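\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\E}{\mathbb E}
\numberwithin{equation}{section}

\begin{document}
\title{The Erd\H{o}s--Rothschild problem for triangles and binary codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F(n,s)$ be the maximum, over $n$-vertex graphs, of the number of $s$-edge-colourings with no monochromatic triangle. Its growth rate was known for $s\le 7$. We determine $F(n,s)$ up to a constant factor for $s=8,16,24$. The extremal graphs are complete $2^{s/2}$-partite, and optimal colourings come from the extended Hamming code, the Nordstrom--Robinson code and the extended Golay code. For every $s\geq 32$ we show that the growth rate is the solution of a logarithmic energy problem on the cube $\{0,1\}^s$, and we compute it with an error exponentially small in $s$. We also answer a question of Pikhurko and Staden in the negative.
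\end{abstract}
\maketitle

\section{Introduction}

A colouring of the edges of a graph $G$ with colours from $[s]=\{1,\dots,s\}$ is \emph{valid} if it has no monochromatic triangle. Let $F(G,s)$ be the number of valid colourings, and let $F(n,s)$ be its maximum over $n$-vertex graphs. A graph attaining the maximum is \emph{extremal}. We write $T_r(n)$ for the balanced complete $r$-partite graph on $n$ vertices. Logarithms are natural.

The study of $F(n,s)$ was initiated by Erd\H{o}s and Rothschild~\cite{Erd} in 1974. Yuster~\cite{Yus} confirmed their conjecture that $T_2(n)$ is extremal for $s=2$ and large $n$. Alon, Balogh, Keevash and Sudakov~\cite{ABKS} proved the same for $s=3$. They also showed that the limit
\[Q(s):=\lim_{n\to\infty}\frac{\log F(n,s)}{n^2/2}\]
exists, computed $Q(4)$, and proved that $e^{Q(s)}=(1+o(1))s/2$ as $s\to\infty$. Pikhurko and Yilma~\cite{PY} showed that $T_4(n)$ is extremal for $s=4$. Botler et al.~\cite{Bot} found $Q(5)$ and showed that $T_8(n)$ is extremal for $s=6$. Pikhurko and Staden~\cite{PS} proved that $T_8(n)$ is also extremal for $s=7$, with colourings given by Hadamard matrices. To our knowledge, $Q(s)$ has not been determined for any $s\geq8$. The known cases led to the following question.

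\begin{problem}[O. Pikhurko, K. Staden, \cite{PS}]\label{prob}
Let $\ell\geq2$ and let $n$ be large. Is $T_{4\ell}(n)$ the unique extremal graph for $s=4\ell-1$? Is one of $T_{4\ell-4}(n)$ and $T_{4\ell}(n)$ extremal for $4\ell-4\le s\le4\ell-2$?
\end{problem}

Our main result solves the first open case and two further cases. In all three, the answer comes from an exceptional binary code.

\begin{theorem}\label{thm:main}
Let $s\in\{8,16,24\}$ and $r=2^{s/2}$. Then $F(n,s)=\Theta(e^{Q(s)n^2/2})$, where
\[e^{16Q(8)}=2^{31},\qquad e^{256Q(16)}=2^{94}\,60^{112},\qquad e^{4096Q(24)}=24\cdot2^{5313}\,12^{2576}.\]
For large $n$, every extremal graph is complete $r$-partite with parts of size $n/r+O(1)$. If moreover $s=8$ or $r$ divides $n$, then $T_r(n)$ is the unique extremal graph.
\end{theorem}

Binary codes also govern the problem for all large $s$. Let $L(d):=\log\max\{d,1\}$, and let $d_H$ denote the Hamming distance.

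\begin{theorem}\label{thm:large}
Let $s\geq32$. Then
\begin{equation}\label{eq:energy}
Q(s)=\max_\mu\sum_{x,y\in\{0,1\}^s}\mu(x)\mu(y)L(d_H(x,y)),
\end{equation}
where $\mu$ ranges over the probability distributions on $\{0,1\}^s$, and
\begin{equation}\label{eq:asymp}
0\le Q(s)-2^{-s}\sum_{d=1}^s\binom sd\log d\le\frac9s\,2^{-2s/5}.
\end{equation}
For large $n$, every extremal complete multipartite graph has at least $2^{2s/5}/6$ parts.
\end{theorem}

For every $n$, some extremal graph is complete multipartite~\cite{PSY}. Inequality~\eqref{eq:asymp} determines the whole asymptotic expansion of $e^{Q(s)}$ in powers of $s$, which begins $\frac s2-\frac14-\frac5{16s}$. Only the first term was known before. We do not evaluate~\eqref{eq:energy} exactly, and we do not prove it for the remaining values of $s$ between $9$ and $31$. The negative answer to Problem~\ref{prob}, however, holds for all $s\ge 8$.

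\begin{prop}\label{prop:had}
If $\ell\geq3$, $4\ell-4\le s\le4\ell-1$ and $n$ is large, then neither $T_{4\ell-4}(n)$ nor $T_{4\ell}(n)$ is extremal.
\end{prop}

We follow the strategy that Norin and Yepremyan~\cite{NY} used for Tur\'an numbers of generalized triangles. One passes to a weighted problem by symmetrization, and shows that its optimal solutions are close to a structured family (weak stability). One then shows that near this family the objective drops \emph{linearly} in the edit distance (local stability), so that optimal solutions lie in the family. Our weighted problem is the one derived by Pikhurko, Staden and Yilma~\cite{PSY}. Our structured family consists of the solutions in which every colour is complete bipartite, that is, of weighted binary codes.

Section~\ref{sec:graphs} contains two lemmas on dense triangle-free graphs. The first is derived from a theorem of Erd\H{o}s, Gy\H{o}ri and Simonovits~\cite{EGS}. The second bounds the density of a union of any number of such graphs. A bound for unions of two graphs was central to the case $s=7$ in~\cite{PS}. In Section~\ref{sec:weak} we combine these lemmas with an expansion of the logarithm to prove weak stability.

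Sections~\ref{sec:local} and~\ref{sec:many} establish local stability. For $s=8,16,24$ we use Delsarte's linear programming method~\cite{Del}, with auxiliary functions obtained by interpolation as in the work of Yudin~\cite{Yud} and Cohn and Kumar~\cite{CK}. Energy minimization among codes of a given size was studied in this way by Ashikhmin and Barg~\cite{AB} and by Cohn and Zhao~\cite{CZ}. Here the size and the weights are free, and the competitors need not be codes at all. In Section~\ref{sec:final} we return to graphs, using a theorem from~\cite{PS}.

\section{Notation and Preliminary Results}\label{sec:prelim}

\subsection{Weighted graphs}
Let $G$ be a graph on a finite set $V$ with a probability distribution $\mu$. Unless stated otherwise, $\Pr$ and $\E$ refer to vertices $x,y$ chosen independently according to $\mu$. The \emph{density} of a set of pairs is the probability that it contains $xy$. Let $\rho(G)$ be the density of the edge set, and let
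\[\eta(G):=1-2\rho(G)\]
be the \emph{defect} of $G$. If $G$ is triangle-free, then $\eta(G)\geq0$ by the Motzkin--Straus theorem~\cite{MS}.

Let $b(G)$ be the minimum, over partitions $V=A\cup B$, of the density of the edges lying inside $A$ or inside $B$. A partition attaining it is a \emph{maximum cut}. For a maximum cut, let $\tau=|\mu(A)-\mu(B)|$ and let $\nu$ be the density of the non-edges between $A$ and $B$. Then $\rho(G)=(1-\tau^2)/2-\nu+b(G)$, that is,
\begin{equation}\label{eq:cut}
\tau^2+2\nu=\eta(G)+2b(G).
\end{equation}

\subsection{Patterns}
A \emph{pattern} $\phi$ on $V$ is a sequence $G_1,\dots,G_s$ of triangle-free graphs on $V$. We put $\phi(xy):=\{c:xy\in E(G_c)\}$ and $d(x,y):=|\phi(xy)|$, so that $d(x,x)=0$. The \emph{value} of a weighted pattern $(\phi,\mu)$ is
\[q(\phi,\mu):=\E L(d(x,y)).\]
We abbreviate $\eta_c=\eta(G_c)$ and $b_c=b(G_c)$. The weighted pattern is \emph{optimal} if its value is $Q(s)$. It is \emph{reduced} if $\mu$ is everywhere positive and $d(x,y)\geq2$ for all $x\ne y$.

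The next statement follows from Theorems 4 and 5 and Lemma 6 of~\cite{PSY}.

\begin{theorem}[O. Pikhurko, K. Staden, Z. Yilma]\label{thm:PSY}
The maximum value of a weighted pattern is $Q(s)$, and it is attained by a reduced one. If $r$ is fixed and a sequence of extremal complete $r$-partite graphs of growing order has part ratios converging to $\mu$, then $(\phi,\mu)$ is optimal for some pattern $\phi$ on $[r]$.
\end{theorem}

We say that $s$ has the \emph{strong extension property} if the following holds for every reduced optimal $(\phi,\mu)$ on a set $V$. Whenever $\phi$ is extended to a pattern on $V\cup\{v\}$ with $\sum_{y\in V}\mu(y)L(d(v,y))=Q(s)$, there is $x\in V$ such that $\phi(vy)=\phi(xy)$ for all $y\in V$. We need a special case of \cite[Theorem~1.6]{PS}.

\begin{theorem}[O. Pikhurko, K. Staden]\label{thm:PS}
Suppose that $s$ has the strong extension property and that every reduced optimal weighted pattern has $r$ vertices and uniform weights. Let $\Phi$ be the set of such patterns on $[r]$. Then for large $n$ every extremal graph is complete $r$-partite with parts $X_1,\dots,X_r$ of size $(1/r+o(1))n$. Moreover, for all but an $o(1)$ fraction of its valid colourings there is $\phi\in\Phi$ such that, for all $i\neq j$, the edges between $X_i$ and $X_j$ have colours in $\phi(ij)$.
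\end{theorem}

Let $s\geq8$. By concavity $L(d)\le\log(s/2)+2d/s-1$ for $d\ge1$, and at $d=0$ this inequality holds with slack $\log(s/2)-1>0$. Taking expectations gives
\begin{equation}\label{eq:jensen}
\log\frac s2-q(\phi,\mu)\geq\frac1s\sum_{c}\eta_c+\Bigl(\log\frac s2-1\Bigr)\sum_x\mu(x)^2.
\end{equation}

\subsection{Codes}
Every subset of $\{0,1\}^s$ carries the pattern $\phi(xy)=\{c:x_c\ne y_c\}$, for which $d=d_H$. For $S\subseteq[s]$, let $\chi_S(x)=(-1)^{\sum_{c\in S}x_c}$ and $\hat\mu(S)=\sum_x\mu(x)\chi_S(x)$. The normalized Krawtchouk polynomial $\kappa_j$ is defined by
\[\kappa_j(d_H(x,y))=\binom sj^{-1}\sum_{|S|=j}\chi_S(x)\chi_S(y).\]
Thus $\kappa_{s-j}(d)=(-1)^d\kappa_j(d)$, and every distribution $\mu$ on the cube satisfies Delsarte's inequalities
\begin{equation}\label{eq:delsarte}
\E\kappa_j(d_H(x,y))=\binom sj^{-1}\sum_{|S|=j}\hat\mu(S)^2\geq0.
\end{equation}
We write $z=z(d):=\kappa_1(d)=1-2d/s$. Expanding $z^k$ as an average over $k$-tuples of coordinates shows that it is a non-negative combination of $\kappa_0,\dots,\kappa_k$. The coefficient of $\kappa_k$ is $s(s-1)\cdots(s-k+1)/s^k$.

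A distribution $\mu$ has \emph{strength} $t$ if $\hat\mu(S)=0$ whenever $1\le|S|\le t$. In that case, for every polynomial $f$ of degree at most $t$, the sum $\sum_y\mu(y)f(d_H(v,y))$ depends neither on $v\in\{0,1\}^s$ nor on $\mu$.

Let $C_8$, $C_{16}$ and $C_{24}$ be the extended Hamming code, the Nordstrom--Robinson code and the extended binary Golay code. We use the following standard facts~\cite{MWS}. The code $C_s$ has $2^{s/2}$ words, and the uniform distribution on it has strength $s/4+1$. The distances from any codeword to the others are listed below, with multiplicities as exponents. The last column gives the value $q_s$ of $C_s$ with uniform weights.
\[\begin{array}{c|l|c}
s&\text{distances}&q_s\\\hline
8&4^{14}\,8^1&1.34297\ldots\\
16&6^{112}\,8^{30}\,10^{112}\,16^1&2.04579\ldots\\
24&8^{759}\,12^{2576}\,16^{759}\,24^1&2.46264\ldots
\end{array}\]
These are the values claimed for $Q(s)$ in Theorem~\ref{thm:main}. Let $U_s:=2^{-s}\sum_{d\geq1}\binom sd\log d$ be the value of the whole cube with uniform weights. For $s\geq32$ we put $q_s:=U_s$. In all cases $Q(s)\geq q_s$.

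\subsection{An expansion of the logarithm}
For $1\le j\le s-1$, let $B_j(d):=\binom{s-d}j/\binom sj$ and
\[\omega_j:=\binom sj\int_0^1\frac{u^{s-j-1}(1-u)^j}{\log(1/u)}\,du=\binom sj\sum_{i=0}^j(-1)^{j-i+1}\binom ji\log(s-i).\]

\begin{lem}\label{lem:log}
For $1\le d\le s$ we have $\log(s/d)=\sum_{j=1}^{s-1}\omega_jB_j(d)$. Moreover,
\begin{gather}
\frac1j\le\omega_j\le\frac1j+\frac1{2(s-j)},\label{eq:omega}\\
U_s\geq\log s-\sum_{j=1}^{s-1}\omega_j2^{-j}\geq\log\frac s2-\frac1s\Bigl(\frac12+\frac1s+\frac{16}{s^2}\Bigr).\label{eq:cube}
\end{gather}
\end{lem}
\begin{proof}
We have $\log(s/d)=\int_0^1(u^{d-1}-u^{s-1})\,du/\log(1/u)$, and the binomial theorem gives
\[u^{d-1}-u^{s-1}=\sum_{j\geq1}\binom{s-d}ju^{s-j-1}(1-u)^j.\]
This proves the identity, and binomial inversion gives the second formula for $\omega_j$. The bounds~\eqref{eq:omega} follow from the beta integral and the inequalities $u\le(1-u)/\log(1/u)\le u+(1-u)/2$.

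Since $\sum_j\omega_j\geq\sum_{j<s}1/j\geq\log s$, the inequality $L(d)\geq\log s-\sum_j\omega_jB_j(d)$ also holds at $d=0$. The mean of $B_j$ on the cube is $2^{-j}$, which gives the first inequality in~\eqref{eq:cube}. For the second, use~\eqref{eq:omega}, $\sum_j2^{-j}/j\le\log2$ and
\[\frac s{s-j}\le1+\frac js+\frac{j^2(j+1)}{s^2},\qquad\sum_{j\geq1}\frac j{2^j}=2,\qquad\sum_{j\geq1}\frac{j^2(j+1)}{2^j}=32.\qedhere\]
\end{proof}

\section{Dense triangle-free graphs}\label{sec:graphs}

Our first lemma says that $b(G)$ is much smaller than $\eta(G)$ when the defect is small. It is a consequence of the following theorem, which is also restated in~\cite{BCLLP}.

\begin{theorem}[P. Erd\H{o}s, E. Gy\H{o}ri, M. Simonovits, \cite{EGS}]\label{thm:EGS}
Let $G$ be a triangle-free graph with $n$ vertices and at least $n^2/5$ edges, where $n$ is large. Then there is an $n$-vertex blowup $H$ of the $5$-cycle with $e(H)\geq e(G)$ that needs at least as many edge deletions as $G$ to become bipartite.
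\end{theorem}

Define
\[\theta(\eta):=0.84\,\eta+0.25\sqrt\eta.\]

\begin{lem}\label{lem:edge}
If a weighted triangle-free graph $G$ has defect $\eta\le0.14$, then $b(G)\le\theta(\eta)\,\eta$.
\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:EGS} to large blowups of $G$ whose part ratios tend to $\mu$. A blowup has a maximum cut that splits no part. Passing to a limit, we therefore obtain non-negative numbers $x_i$, $i\in\mathbb Z_5$, with sum $1$ such that
\[\eta\geq1-4\sum_ix_ix_{i+1},\qquad b(G)\le2\min_ix_ix_{i+1}.\]
We may assume that $y:=x_1$ is the smallest of them. Put $u:=\min\{x_2,x_5\}-y$. Then
\begin{align*}
\sum_ix_ix_{i+1}&=(x_2+x_4)(x_3+x_5)+y^2-(x_2-y)(x_5-y)\\
&\le(1-y)^2/4+y^2-u^2,
\end{align*}
so $\eta\geq2y-5y^2+4u^2$. As $y\le1/5$ and $\eta\le0.14$, this forces $y<0.091$. Hence $y\le(\eta-4u^2)/1.545$. Since $u(\eta-4u^2)\le\eta^{3/2}/(3\sqrt3)$, we conclude that
\[b(G)\le2y^2+2yu\le\frac{2\eta^2}{1.545^2}+\frac{2\eta^{3/2}}{1.545\cdot3\sqrt3}\le\theta(\eta)\,\eta.\qedhere\]
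\end{proof}

For a weighted pattern and $S\subseteq[s]$, let $h(S):=\Pr[\phi(xy)\cap S=\emptyset]$. A code satisfies $h(S)\geq2^{-|S|}$. The next lemma extends this bound to all patterns. It will be important that one colour of our choice contributes no error.

\begin{lem}\label{lem:union}
If $|S|=j$ and $c_0\in S$, then
\[h(S)\geq2^{-j}-\sum_{c\in S\setminus\{c_0\}}\min\{2^{1-j}\eta_c,\;b_c\}.\]
\end{lem}
\begin{proof}
We first recall an observation from~\cite{EFPS}: a triangle-free graph has two disjoint independent sets of total weight at least $1-\eta$. This is trivial if $\rho=0$. Otherwise, let $\deg(x)$ be the weight of the neighbourhood of $x$. The mean of $\deg(x)+\deg(y)$, conditioned on $xy$ being an edge, is $2\E[\deg(x)^2]/\rho\geq2\rho$. So the neighbourhoods of the ends of some edge are as required.

Let $S_1$ consist of the colours $c\in S\setminus\{c_0\}$ with $2^{1-j}\eta_c\le b_c$, and let $S_2=S\setminus(S_1\cup\{c_0\})$. For $c\in S_1$, take two independent sets of $G_c$ as above and discard the vertices outside them. For $c\in S_2$, take a maximum cut of $G_c$. The remaining set $V'$ is divided into $2^{j-1}$ cells, some of which may be empty.

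In a cell $W$, the pairs that are not edges of $G_{c_0}$, including those with $x=y$, have density at least $\mu(W)^2/2$. By the Cauchy--Schwarz inequality, their total density is at least
\[2^{-j}\mu(V')^2\geq2^{-j}\Bigl(1-2\sum_{c\in S_1}\eta_c\Bigr).\]
None of these pairs has a colour in $S_1$, and those with a given colour $c\in S_2$ have density at most $b_c$.
\end{proof}

\section{Weak stability}\label{sec:weak}

In this section we show that every colour of an optimal pattern has small defect.

\begin{theorem}\label{thm:weak}
Let $s\in\{8,16,24\}$ or $s\geq32$, and let $(\phi,\mu)$ be a weighted pattern of value at least $q_s$. Then $\eta_c\le\varepsilon_s$ for all $c$, where
\[\varepsilon_8=0.076,\quad\varepsilon_{16}=0.045,\quad\varepsilon_{24}=0.021,\quad\varepsilon_s=18\cdot2^{-2s/5}\ \text{ for } s\geq32.\]
If $s\geq32$, then $\phi$ has at least $2^{2s/5}/6$ vertices.
\end{theorem}
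\begin{proof}
We choose numbers $w_1,\dots,w_m$ with
\begin{equation}\label{eq:w}
0\le w_j\le\omega_j,\qquad w_1\geq1,\qquad\sum_jw_j\le\log s,
\end{equation}
and put $\Lambda:=\log s-\sum_jw_j2^{-j}$. For $s=8,16,24$ they are given below. Every entry but the last in its row is $1000\,\omega_j$ rounded down. For the last entries, use $\omega_j\geq1/j$ when $s=8,16$, and $\omega_{10}=0.132\ldots$ when $s=24$.
\[\begin{array}{c|l|c}
s&1000w_1,\ 1000w_2,\ \dots&\Lambda\\\hline
8&1068,\,577,\,422,\,12&1.34769\ldots\\
16&1032,\,534,\,370,\,289,\,242,\,212,\,93&2.04717\ldots\\
24&1021,\,522,\,356,\,274,\,225,\,192,\,170,\,153,\,141,\,124&2.46307\ldots
\end{array}\]

For $s\geq32$, let $m=\lfloor2s/5\rfloor$ and $w_j=\omega_j$ for $j\le m$. Then~\eqref{eq:w} holds, since by~\eqref{eq:omega}
\begin{align*}
\sum_{j\le m}\omega_j&\le\log m+0.578+\frac1{2m}+\frac12\log\frac{s-1}{s-1-m}\\
&\le\log s-0.916+0.578+0.042+0.267<\log s.
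\end{align*}
If $j=m+1+k\le s-1$ with $k\geq0$, then $s/j\le5/2$ and $s/(2(s-j))\le k+1$. Thus~\eqref{eq:omega} and~\eqref{eq:cube} give
\begin{equation}\label{eq:tail}
\Lambda-U_s\le\sum_{j>m}\omega_j2^{-j}\le\frac{2^{-m-1}}s\sum_{k\geq0}\frac{k+7/2}{2^k}=\frac9s\,2^{-m-1}\le\frac9s\,2^{-2s/5}.
\end{equation}
In every case we now have $2s(\Lambda-q_s)\le\varepsilon_s$.

Order the colours so that $\eta_1\geq\dots\geq\eta_s$. We have $s(\log(s/2)-q_s)\le0.56$, directly for $s=8,16,24$ and by~\eqref{eq:cube} for $s\geq32$. So $\eta_i\le0.56/i$ by~\eqref{eq:jensen}, and Lemma~\ref{lem:edge} gives
\begin{equation}\label{eq:beta}
2b_i\le\beta(i)\,\eta_i\quad\text{for }i\geq4,\qquad\text{where }\beta(x):=2\theta(0.56/x).
\end{equation}

By Lemma~\ref{lem:log} and~\eqref{eq:w}, we have $L(d)\le\log s-\sum_jw_jB_j(d)$ for all $0\le d\le s$. The expectation $h_j:=\E B_j(d(x,y))$ is the mean of $h(S)$ over the $j$-element sets $S$. Hence
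\begin{equation}\label{eq:slack}
\Lambda-q(\phi,\mu)\geq\sum_{j=1}^mw_j(h_j-2^{-j}).
\end{equation}
Here $h_1-\frac12=\frac1{2s}\sum_i\eta_i$. For $j\geq2$ we apply Lemma~\ref{lem:union} with $c_0=\min S$. A random $j$-set contains $i$ with probability $j/s$. Given this, it contains a smaller colour with probability at most
\[\pi_{ij}:=\min\Bigl\{1,\frac{(j-1)(i-1)}{s-1}\Bigr\}.\]
Therefore
\begin{equation}\label{eq:main}
\Lambda-q(\phi,\mu)\geq\frac1{2s}\sum_{i=1}^s(w_1\eta_i-R_i),
\end{equation}
where
\[R_i:=\sum_{j=2}^mjw_j\,\pi_{ij}\min\{2^{2-j}\eta_i,\,2b_i\}.\]

We claim that $R_i\le\eta_i$ for every $i$. On $[1,\infty)$ the function $\beta(x)$ decreases and $(x-1)\beta(x)$ increases, and $3\beta(4)>1$. Using~\eqref{eq:beta} for $i\geq4$, and the first term of the minimum for $i\le3$, we obtain
\begin{align*}
\pi_{i2}\min\{\eta_i,2b_i\}&\le\max\Bigl\{\beta(s),\frac2{s-1}\Bigr\}\eta_i,\\
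\pi_{i3}\min\{\eta_i/2,2b_i\}&\le\beta\Bigl(\frac{s+1}2\Bigr)\eta_i.
\end{align*}
For the second bound, consider $i\le(s+1)/2$ and $i\geq(s+1)/2$ separately. It follows that $R_i\le K\eta_i$, where
\[K:=2w_2\max\Bigl\{\beta(s),\frac2{s-1}\Bigr\}+3w_3\,\beta\Bigl(\frac{s+1}2\Bigr)+\sum_{j=4}^mjw_j2^{2-j}.\]
For $s=8,16,24$ the number $K$ is less than $0.84$, $0.97$ and $0.88$, respectively. For $s\geq32$ we have $jw_j\le4/3$ by~\eqref{eq:omega}, so
\[K\le\tfrac43\bigl(\beta(32)+\beta(16.5)+\tfrac12\bigr)<\tfrac43(0.096+0.150+0.5)<1.\]
This proves the claim.

Since $R_1=0$ and $w_1\geq1$, inequality~\eqref{eq:main} gives $\eta_1\le2s(\Lambda-q(\phi,\mu))\le\varepsilon_s$. In particular,
\begin{equation}\label{eq:upper}
q(\phi,\mu)\le\Lambda.
\end{equation}

Finally, let $s\geq32$ and let $\phi$ have $r$ vertices. Then $h_m\geq\Pr[x=y]\geq1/r$. The argument above also shows that the terms of~\eqref{eq:slack} with $j<m$ have a non-negative sum. So $w_m(1/r-2^{-m})\le\Lambda-U_s$. As $w_m\geq5/(2s)$, inequality~\eqref{eq:tail} gives $1/r\le5.6\cdot2^{-m-1}<6\cdot2^{-2s/5}$.
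\end{proof}

\section{Local stability for $8$, $16$ and $24$ colours}\label{sec:local}

Throughout this section $s\in\{8,16,24\}$ and $t=s/4+1$. Let $D$ be the set of non-zero distances in $C_s$.

\begin{theorem}\label{thm:local}
We have $Q(s)=q_s$. Every reduced optimal weighted pattern is a uniformly weighted code of size $2^{s/2}$ and strength $t$ whose non-zero distances lie in $D$. Moreover, $s$ has the strong extension property.
\end{theorem}

The proof uses two lemmas. Let $z_1,\dots,z_t$ be the following nodes, listed with multiplicity:
\[\begin{array}{ll}
-1,\ 0,\ 0&\text{for }s=8,\\[2pt]
-1,\ -\frac14,\ 0,\ 0,\ \frac14&\text{for }s=16,\\[2pt]
-1,\ -\frac13,\ -\frac13,\ 0,\ 0,\ \frac13,\ \frac13&\text{for }s=24.
\end{array}\]
As a set, they are the numbers $z(d)$ with $d\in D$. Put $N(z):=\prod_i(z-z_i)$.

\begin{lem}\label{lem:atom}
Let $\mu$ be a distribution of strength $t$ on $\{0,1\}^s$, and let $v\in\{0,1\}^s$. If $d_H(v,y)\in D\cup\{0\}$ for all $y$ in the support of $\mu$, then $\mu(v)=2^{-s/2}$.
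\end{lem}
\begin{proof}
We have $\sum_y\mu(y)N(z(d_H(v,y)))=\mu(v)N(1)$, and $N(1)\neq0$. Since $N$ has degree $t$, the left side is unchanged when $\mu$ is replaced by the uniform distribution on $C_s$ and $v$ by a codeword.
\end{proof}

Let $g(d):=\log(s/2)-L(d)$ and $\Gamma:=\frac13\log3$. Note that $\Gamma>1/3$, and that $L(d)\le\Gamma d$ for all integers $d\geq0$. In the next lemma, (a) and (b) give a linear programming bound for codes. Property (c) will let us extend it to patterns.

\begin{lem}\label{lem:P}
There is a function $P=a_0+\sum_{j=1}^sa_j\kappa_j$ on $\{0,\dots,s\}$ such that
\begin{itemize}
\item[(a)] $a_0=\log(s/2)-q_s$, $a_1\geq1$, $a_j>0$ for $1\le j\le t$, and $a_j\geq0$ for $j>t$;
\item[(b)] $P(d)\le g(d)$, with equality exactly when $d\in D\cup\{0\}$;
\item[(c)] $P(d')\le g(d)+\Gamma(d-d')$ whenever $0\le d'<d\le s$.
\end{itemize}
\end{lem}
\begin{proof}
Let $f(z)=-\log(1-z)$, so that $g(d)=f(z(d))$ for $d\geq1$. Let $p$ be the polynomial of degree at most $t$ that agrees with $f$ at the nodes, counted with multiplicity, and satisfies $p(1)=\log(s/2)$. Solving for its even and odd parts separately gives $p(z)=z+\sum_{k=2}^tp_kz^k$, where to six decimal places
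\[\begin{array}{c|cccccc}
s&p_2&p_3&p_4&p_5&p_6&p_7\\\hline
8&.346574&.039721\\
16&.504519&.343762&.188628&.042533\\
24&.499204&.331551&.262462&.230412&.134214&.027063
\end{array}\]
Put $P(d):=p(z(d))$ for $s=8,24$, and
\[P(d):=p(z(d))-\frac{\kappa_4(d)-\kappa_{12}(d)}{200}\qquad\text{for }s=16.\]
The subtracted term is $0$ for even $d$ and $\kappa_4(d)/100$ for odd $d$. Hence $P=g$ on $D\cup\{0\}$ in all three cases.

The coefficients $p_k$ are positive, and for $s=16$ the coefficient of $\kappa_4$ in $p_4z^4$ exceeds $0.12$. This gives the inequalities in (a). Averaging $g(d)=p(z(d))$ over pairs of words of $C_s$, which has strength $t$, gives the value of $a_0$.

To prove (b), we write the interpolation error as a divided difference:
\[f(z)-p(z)=N(z)\bigl(f[z_1,\dots,z_t,z]-p_t\bigr)\qquad(-1\le z<1).\]
By the Hermite--Genocchi formula, $f[z_1,\dots,z_t,z]$ is the mean of $f^{(t)}(\xi)/t!=1/(t(1-\xi)^t)$, where $\xi$ is a uniformly random convex combination of $z_1,\dots,z_t,z$. The nodes sum to $-1$, so the mean of $\xi$ is at least $-2/(t+1)$. By Jensen's inequality,
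\[f[z_1,\dots,z_t,z]\geq\frac1t\Bigl(\frac{t+1}{t+3}\Bigr)^t.\]
For $t=3,5,7$ the right side exceeds $0.098$, $0.047$ and $0.029$, respectively, and so it exceeds $p_t$. Thus $f-p$ has the same sign as $N$ on $[-1,1)$. This proves (b) for $s=8,24$, and for even $d$ when $s=16$.

Let $s=16$. At $d=1,3,5,7$, the values of $1820\,\kappa_4(d)=1820\,\kappa_4(16-d)$ are $910$, $78$, $-50$ and $14$. For $d=1,3,13,15$, both $N(z(d))$ and $\kappa_4(d)$ are positive, so $P(d)<g(d)$. For the four remaining values of $d$, the two entries below have a positive sum, which completes the proof of (b).
\[\begin{array}{c|rrrr}
d&5&7&9&11\\\hline
10^5\bigl(g(d)-p(z(d))\bigr)&188.2&-7.0&-3.9&31.2\\
10^5\,\kappa_4(d)/100&-27.5&7.7&7.7&-27.5
\end{array}\]

It remains to prove (c). If $d'\geq3$, then $P(d')\le g(d')\le g(d)+(d-d')/3$. Suppose that $d'\le2$. The polynomial $p$ is convex on $[0,1]$, and
\[p(z(0))=\log(s/2),\qquad p(z(3))\le g(3)=\log(s/2)-3\Gamma.\]
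Hence $P(d')\le p(z(d'))\le\log(s/2)-\Gamma d'$. Since $g(d)\geq\log(s/2)-\Gamma d$, property (c) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $(\phi,\mu)$ be a reduced optimal weighted pattern on $V$. Choose a maximum cut in each colour, and let $x^*\in\{0,1\}^s$ record the sides containing $x$. For a pair $x,y$, write $d=d(x,y)$ and $d^*=d_H(x^*,y^*)$. Let $k$ be the number of colours $c\in\phi(xy)$ with $x^*_c=y^*_c$. Then $k\geq\max\{0,d-d^*\}$ and $\E k=\sum_cb_c$. We claim that
\begin{equation}\label{eq:point}
g(d)\geq P(d^*)+\frac{d^*-d}s-\Bigl(\Gamma-\frac1s\Bigr)k.
\end{equation}
If $x=y$, then $d=d^*=k=0$ and equality holds. Otherwise $d\geq2$. If $d^*\geq d$, then $g(d)-g(d^*)=\log(d^*/d)\geq(d^*-d)/s$, and we apply Lemma~\ref{lem:P}(b). If $d^*<d$, we apply Lemma~\ref{lem:P}(c).

Now $(d^*-d)/s=(z(d)-z(d^*))/2$ and $\E z(d)=\frac1s\sum_c\eta_c$. Also, $\E[P(d^*)-z(d^*)/2]\geq a_0$ by Lemma~\ref{lem:P}(a) and~\eqref{eq:delsarte}. Taking expectations in~\eqref{eq:point}, we get
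\[q(\phi,\mu)\le q_s-\frac1s\sum_c\Bigl(\frac{\eta_c}2-(s\Gamma-1)b_c\Bigr).\]
By Theorem~\ref{thm:weak} and Lemma~\ref{lem:edge}, $b_c\le\theta(\varepsilon_s)\eta_c$. For $s=8,16,24$, the number $(s\Gamma-1)\theta(\varepsilon_s)$ is less than $0.26$, $0.45$ and $0.43$, respectively. We obtain the linear stability bound
\[Q(s)=q(\phi,\mu)\le q_s-\frac1{20s}\sum_c\eta_c.\]
Therefore $Q(s)=q_s$ and $\eta_c=b_c=0$ for all $c$. By~\eqref{eq:cut}, every $G_c$ is complete bipartite, so $d=d^*$. Since the pattern is reduced, the map $x\mapsto x^*$ is injective, and we identify $V$ with its image.

We now have equality throughout in $\E g(d)\geq\E P(d)\geq a_0$. So the non-zero distances in $V$ lie in $D$, and
\begin{equation}\label{eq:vanish}
\hat\mu(S)=0\quad\text{whenever }S\neq\emptyset\text{ and }a_{|S|}>0.
\end{equation}
In particular, $\mu$ has strength $t$. By Lemma~\ref{lem:atom} it is uniform on $2^{s/2}$ words.

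Finally, extend $\phi$ to a new vertex $v$. The neighbourhood of $v$ in colour $c$ lies in one side of $G_c$. Hence there is $x\in\{0,1\}^s$ such that $\phi(vy)\subseteq\{c:x_c\ne y_c\}$ for all $y\in V$. By~\eqref{eq:vanish},
\[\sum_y\mu(y)g(d(v,y))\geq\sum_y\mu(y)g(d_H(x,y))\geq\sum_y\mu(y)P(d_H(x,y))=a_0.\]
If $\sum_y\mu(y)L(d(v,y))=Q(s)$, then both inequalities are equalities. The second equality and Lemma~\ref{lem:atom} show that $x\in V$, and so $\phi(vx)=\emptyset$. The first gives $\phi(vy)=\phi(xy)$ for $y\ne x$, because $d_H(x,y)\geq2$. This is the strong extension property.
\end{proof}

\section{Local stability for many colours}\label{sec:many}

For $s\geq32$ the defects are so small that no auxiliary function is needed.

\begin{theorem}\label{thm:bip}
If $s\geq32$, then every colour of a reduced optimal weighted pattern is a complete bipartite graph.
\end{theorem}
\begin{proof}
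Fix a colour $c$ and a maximum cut $(A,B)$ of $G_c$ with $\mu(A)\geq\mu(B)$. Let $\tau$ and $\nu$ be as in~\eqref{eq:cut}, and put $\varepsilon:=19\cdot2^{-2s/5}<0.0027$. By Theorem~\ref{thm:weak} and Lemma~\ref{lem:edge},
\[\tau^2+2\nu\le(1+2\theta(\varepsilon_s))\,\varepsilon_s\le\varepsilon.\]
In particular, $\tau<0.052$. Also $s\,\theta(\varepsilon)<1/2$, since this holds for $s=32$ and the left side decreases with $s$.

Let $\mu'$ be the distribution equal to $\mu/(1+\tau)$ on $A$ and to $\mu/(1-\tau)$ on $B$. Both sides have $\mu'$-weight $1/2$, so the defect of $G_c$ with respect to $\mu'$ is at most $2\nu/(1-\tau^2)\le\varepsilon$. We apply Lemma~\ref{lem:edge} with $\mu'$. Since $\mu\le(1+\tau)\mu'$, this gives
\[b_c\le(1+\tau)^2\,\theta(\varepsilon)\,\frac{2\nu}{1-\tau^2}\le\frac{1.2\,\nu}s.\]

Replace $G_c$ by the complete bipartite graph with sides $A$ and $B$. As the pattern is reduced, $L(d(x,y))$ increases by at least $1/s$ on each added edge. It decreases by at most $\log2$ on each deleted edge. The value therefore grows by at least $(1-1.2\log2)\nu/s$. Optimality forces $\nu=0$, and then $b_c=0$.
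\end{proof}

\section{Proofs of the main results}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:local} gives the value of $Q=Q(s)$ and shows that Theorem~\ref{thm:PS} applies with $r=2^{s/2}$. For $\mathbf n=(n_1,\dots,n_r)$ with sum $n$, let
\[Z(\mathbf n):=\sum_{\phi\in\Phi}\prod_{i<j}|\phi(ij)|^{n_in_j}=\sum_{\phi\in\Phi}\exp\Bigl(\frac{n^2}2q(\phi,\mathbf n/n)\Bigr).\]
When all $n_i\to\infty$, the complete $r$-partite graph with these part sizes has at least $(1-o(1))Z(\mathbf n)$ valid colourings. Indeed, almost every colouring that follows $\phi$ uses all colours of each $\phi(ij)$, and so determines $\phi$. By Theorem~\ref{thm:PS}, an extremal graph is such a graph and has at most $(1+o(1))Z(\mathbf n)$ valid colourings. Thus its part sizes satisfy
\begin{equation}\label{eq:Z}
Z(\mathbf n)\geq(1-o(1))Z(\mathbf n_0),
\end{equation}
where $\mathbf n_0$ lists the part sizes of $T_r(n)$.

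Let $\phi\in\Phi$ and let $\xi$ be the uniform distribution on its vertices. All its distances lie in $D\cup\{0\}$, where $g=P$. By~\eqref{eq:delsarte} and~\eqref{eq:vanish}, every distribution $\mu$ on its vertices satisfies
\[Q-q(\phi,\mu)=\sum_{j\geq1}a_j\binom sj^{-1}\sum_{|S|=j}\bigl(\hat\mu(S)-\hat\xi(S)\bigr)^2.\]
The right side is a quadratic form in $\mu-\xi$. It vanishes only if $\mu$ has strength $s/4+1$, and then $\mu=\xi$ by Lemma~\ref{lem:atom}. So it is positive definite on vectors with sum zero. As $\Phi$ is finite, there are constants $c_1,c_2>0$ such that
\[e^{-c_2\sigma}\le\frac{Z(\mathbf n)}{|\Phi|\,e^{Qn^2/2}}\le e^{-c_1\sigma},\qquad\text{where }\sigma:=\sum_i(n_i-n/r)^2.\]
Together with~\eqref{eq:Z}, this shows that $\sigma=O(1)$ for extremal graphs, and that $F(n,s)=\Theta(e^{Qn^2/2})$. If $r$ divides $n$, it shows that the integer $\sigma$ is $o(1)$, and hence zero.

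Now let $s=8$. In every $\phi\in\Phi$ the non-zero distances are $4$ and $8$, and the mean distance from each vertex is $4$. So the pairs at distance $8$ form a perfect matching of $[16]$. By symmetry, all perfect matchings $M$ occur equally often. Thus $Z(\mathbf n)$ is a constant multiple of
\[\sum_M2^{n^2-E_M(\mathbf n)},\qquad\text{where }E_M(\mathbf n):=\sum_in_i^2-\sum_{ij\in M}n_in_j.\]
Suppose that a largest part $n_i$ and a smallest part $n_j$ differ by $\Delta\geq2$, and move one vertex from the former to the latter. If $ij\in M$, then $E_M$ decreases by $3(\Delta-1)>0$. If instead $ik,jl\in M$, then it decreases by $2\Delta-2-(n_k-n_l)\geq\Delta-2\geq0$. Hence $Z(\mathbf n)<Z(\mathbf n_0)$ for every unbalanced $\mathbf n$. The ratio $Z(\mathbf n)/Z(\mathbf n_0)$ depends only on the numbers $n_i-\lfloor n/16\rfloor$, which are bounded for extremal graphs. So~\eqref{eq:Z} forces $\mathbf n$ to be balanced when $n$ is large.
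\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Every distribution on the cube defines a weighted pattern, and by Theorem~\ref{thm:bip} every reduced optimal one has this form. So~\eqref{eq:energy} follows from Theorem~\ref{thm:PSY}. Inequality~\eqref{eq:asymp} follows from $Q(s)\geq U_s$, \eqref{eq:upper} and~\eqref{eq:tail}. If the last assertion failed for infinitely many $n$, then by passing to a subsequence and applying Theorem~\ref{thm:PSY} we would get an optimal weighted pattern with fewer than $2^{2s/5}/6$ vertices. This contradicts Theorem~\ref{thm:weak}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:had}]
The case $s=8$ is contained in Theorem~\ref{thm:main}. Let $s\geq9$ and $r\in\{4\ell-4,4\ell\}$, and suppose that $T_r(n)$ is extremal for infinitely many $n$. By Theorem~\ref{thm:PSY} there is an optimal pattern on $r$ vertices with uniform weights. So~\eqref{eq:jensen} gives
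\begin{equation}\label{eq:delta}
\delta:=s\Bigl(\log\frac s2-Q(s)\Bigr)\geq\frac sr\Bigl(\log\frac s2-1\Bigr).
\end{equation}
If $s\geq13$, then $s/r\geq4/5$ and the right side exceeds $0.69$. But $\delta<0.68$ by~\eqref{eq:cube}.

For $9\le s\le12$, take the rows of a Hadamard matrix of order $12$ together with their negatives, and keep $s$ coordinates. The original $24$ words form a code of strength $3$. This determines the distances from a word of the punctured code, and its value bounds $\delta$ as follows.
\[\begin{array}{c|cccc}
s&9&10&11&12\\\hline
\text{distances}&3^2\,4^9\,5^9\,6^2\,9^1&4^5\,5^{12}\,6^5\,10^1&5^{11}\,6^{11}\,11^1&6^{22}\,12^1\\
\delta<&0.44&0.47&0.51&0.55
\end{array}\]
These bounds contradict~\eqref{eq:delta} unless $(s,r)=(9,12)$.

In the remaining case the same code gives $72\,Q(9)>104.81$. On the other hand, $72\,Q(9)$ is the sum of $L(d)$ over the $66$ pairs of vertices of our pattern. For $0\le d\le9$ we have
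\[L(d)\le\log5+\frac{d-5}2\log\frac32-\frac{1+(-1)^d}4\log\frac{25}{24}.\]
If some colour is not $K_{6,6}$, then by Mantel's theorem the numbers $d$ sum to at most $323$. The sum of $L(d)$ is then at most $66\log5-\frac72\log\frac32<104.81$. If every colour is $K_{6,6}$, then the numbers $d$ sum to $324$. The pairs with odd $d$ then form a bipartite graph, so at least $30$ pairs have even $d$. In this case the sum is at most $66\log5-3\log\frac32-15\log\frac{25}{24}<104.4$. Both cases are impossible.
\end{proof}

\end{document}
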